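\documentclass{amsart}

\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage{mathrsfs}

\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\real}{\mathbb{R}}
\newcommand{\integer}{\mathbb{Z}}
\newcommand{\tor}{\mathbb{T}}
\newcommand{\hyp}{\mathbb{H}^2}
\newcommand{\eik}{\mathscr{E}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\numberwithin{equation}{section}

\begin{document}

\title[THE CENTER THEOREM WITH NO CONJUGATE POINTS]{THE CENTER THEOREM FOR THREE-MANIFOLDS WITH NO CONJUGATE POINTS}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Every central Busemann function of a compact Riemannian three-manifold with no conjugate points is totally geodesic. Thus the splitting theorems of O'Sullivan and Eberlein hold in dimension three with no further hypothesis, and every metric with no conjugate points on the product of a surface and a circle is locally a product. In all dimensions, the metrics that split form an open and closed subset of the space of metrics with no conjugate points.
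\end{abstract}

\maketitle

\section{Introduction}

Burago--Ivanov's theorem that Riemannian tori with no conjugate points are flat \cite{BI} is the extreme case of a conjectural center theorem: if a compact manifold $N$ has no conjugate points and the center $Z(\pi_1(N))$ has rank $k$, then the universal cover $\hat N$ should split off a Euclidean factor $\real^k$. This is due to Wolf \cite{Wolf} in nonpositive curvature and to O'Sullivan \cite{OS} when there are no focal points; see also Eberlein \cite{Eb82}.

Each $z \in Z(\pi_1(N))$ determines a vector field $\omega_z$, tangent to the closed geodesics that represent $z$, whose lift is the gradient of a so-called central Busemann function. Dibble \cite{Dibble} gave several conditions equivalent to the linearity of $z \mapsto \omega_z$, proved the center theorem assuming that central Busemann functions are convex or concave, and asked whether it holds in general \cite[Question 6.1]{Dibble}. The main result here removes the assumption in the first dimension in which the question is open.

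\begin{theorem}\label{main}
Let $N$ be a compact three-dimensional $C^\infty$ Riemannian manifold with no conjugate points. Then $\omega_z$ is parallel for each $z \in Z(\pi_1(N))$.
\end{theorem}

\noindent The essential case is $\Sigma \times S^1$ with $\Sigma$ a surface of higher genus, where the problem has been attributed to Burago. The preprint \cite{Tch} announces a splitting in that case, but its arguments take the circle action to be isometric \cite[Section 2.2]{Tch}, which is the point at issue. There is no general reduction to nonpositive curvature: a recent preprint \cite{OAI} constructs a closed three-manifold with no conjugate points that admits no nonpositively curved metric.

The second result holds in all dimensions.

\begin{theorem}\label{open closed}
Let $N$ be a compact manifold, $z \in Z(\pi_1(N))$, and $\mathscr{N}$ the space of smooth metrics on $N$ with no conjugate points, in the $C^\infty$ topology. The metrics for which $\omega_z$ is parallel form an open and closed subset of $\mathscr{N}$.
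\end{theorem}

\noindent Since a function with parallel gradient is convex, the results of \cite{Dibble} give the following.

\begin{corollary}
Let $(N,h)$ be a compact $C^\infty$ Riemannian manifold with no conjugate points and $k$ the rank of $Z(\pi_1(N))$. Suppose that $\dim N = 3$, or that the component of $h$ in $\mathscr{N}$ contains a metric with convex central Busemann functions, such as one with no focal points. Then the following hold:\\
(a) The map $z \mapsto \omega_z$ is linear;\\
(b) $\hat N$ is isometric to a product $\hat H \times \real^k$;\\
(c) $N$ is foliated by flat, totally geodesic $k$-tori;\\
(d) A finite cover of $N$ is diffeomorphic to a product with $\tor^k$.
\end{corollary}

The proof of Theorem \ref{main} uses the first integral $I(v) = b_v(zx) - b_v(x)$ of the geodesic flow, where $b_v$ is the Busemann function of an arbitrary unit vector. It is constructed in Section \ref{action}. Although $I$ is at first known only to be continuous, it satisfies the equipartition identity of a classical action variable (Section \ref{formula}). A rearrangement inequality then forces $I$ to be linear in $v$ (Section \ref{proof main}). Volume identities were used for tori, under additional regularity hypotheses, by Croke--Kleiner \cite{CK}. The proof of Theorem \ref{open closed}, in Section \ref{proof open}, is independent. The unrestricted center theorem in dimensions at least four is not proved here.

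\section{Preliminaries}

Manifolds are connected and without boundary. Let $(N,h)$ be compact, smooth, and without conjugate points. Write $\Gamma = \pi_1(N)$, and denote by $d$ the distance on $\hat N$ and by $S_x$ the unit sphere at $x$. For $v \in S_x$, let $\gamma_v$ be its geodesic and $b_v = \lim_{s \to \infty} [s - d(\gamma_v(s),\cdot)]$. For nontrivial $R \in \Gamma$, set $d_R(x) = d(x,Rx)$ and $|R| = \inf d_R$. The following is contained in \cite[Lemmas 2.1 and 2.2, the proof of the latter, and Proposition 3.1]{IK}, which builds on \cite{CS}.

\begin{theorem}[Croke--Schroeder, Ivanov--Kapovitch]\label{axes}
The value $|R|$ is attained, exactly on the axes of $R$. For $\eps > 0$, the set $\{d_R \leq |R| + \eps\}$ is path connected. The axes of $R$ all have the same Busemann function $b_R$, up to constants, and $b_R \circ R = b_R + |R|$.
\end{theorem}

\noindent If $z$ is central, then $d_z$ is constant and $\omega_z$ lifts to the smooth field $x \mapsto \exp_x^{-1}(zx) = |z| \nabla b_z(x)$ \cite{Dibble}.

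Let $\eik$ be the set of $C^1$ functions on $\hat N$ with gradient of length one. It contains the Busemann functions \cite{Esch}. The gradient lines of $u \in \eik$ are geodesics, so at each point $u$ is pinched between distance functions from two points one unit away. Hence $\nabla u$ is uniformly Lipschitz, and $\eik$ modulo constants is compact in $C^1_{\mathrm{loc}}$. The \textbf{excess} of a geodesic segment $\gamma = [x,y]$ with respect to $u$ is
\[
d(x,y) - u(y) + u(x) = \frac{1}{2} \int |\gamma' - \nabla u|^2 \, ds.
\]
Thus segments of length at least one and small excess have velocity uniformly close to $\nabla u$.

Let $J$ be a normal Jacobi tensor with $J(0) = 0$ and $J'(0) = \mathrm{Id}$. Then
\begin{equation}\label{jacobi}
\int_1^\infty \|J(s)^{-1}\|^2 \, ds \leq C \quad \textrm{and} \quad \sup_{s \geq 1} \|J(s)^{-1}\| \leq C,
\end{equation}
with $C$ independent of the geodesic (cf. \cite{Green, Eb73}). Indeed, if $U_r$ is the value at time one of the Riccati solution with pole at $r$, then
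\[
J(1) \Big[\int_1^T (J^*J)^{-1} \, ds\Big] J(1)^* = (U_0 - U_T)^{-1} \leq (U_0 - U_{-1})^{-1}.
\]
The second bound follows from the first, since $J'J^{-1}$ is uniformly bounded for $s \geq 1$.

From here through Section \ref{formula}, $\dim N = 3$ and $z$ is a nontrivial central element. The next lemma is the device used for the Mather quotient in \cite{FFR}.

\begin{lemma}\label{sard}
For $u,u' \in \eik$, the critical values of $u - u'$ form a null set.
\end{lemma}

\begin{proof}
The critical set is a union of common gradient lines, along which $u - u'$ is constant. Each such line meets one of countably many smooth discs, and Sard's theorem holds for $C^{1,1}$ functions of two variables \cite{Bates}.
\end{proof}

Write $t = b_z$ and $e = \nabla t$. The flow of $e$ identifies $\hat N$ smoothly with $H \times \real$, where $H$ is a plane, and each $\alpha \in \Gamma$ acts by $(p,t) \mapsto (\alpha p, t + \vartheta(\alpha))$ for a homomorphism $\vartheta$. The elements acting trivially on $H$ form a central cyclic group. Replace $z$ by its generator and rescale, so that $z(p,t) = (p,t+1)$. Then $G = \Gamma/\langle z \rangle$ acts faithfully, properly, and cocompactly on $H$. After passing to a finite cover, $\Sigma = H/G$ is a closed oriented surface with fundamental group $G$. If it is a torus, then commutators lie in $\langle z \rangle \cap \ker \vartheta = \{1\}$, so $N$ is a torus and is flat \cite{BI}. One may therefore identify $H$ with $\hyp$, on which $G$ acts by isometries.

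Orient $\hat N$ by $dt \wedge d\vol_{\hyp}$ and set $\tau(v) = dt(v)$. The lines $\{p\} \times \real$ are \textbf{vertical}, and \textbf{horizontal} distances are those between projections to $\hyp$. Since $d(x,y)$ is at most $|t(x) - t(y)|$ plus a constant times the horizontal distance, geodesics along which $|\tau| \leq 1 - \delta$ project to quasi-geodesics, with constants depending only on $\delta$. The Morse lemma will be applied to these without further comment.

Let $\eik_a = \{ u \in \eik : u \circ z = u + a \}$. If $u \in \eik_a$, then $|a| \leq 1$. If $\nabla u = \pm e$ at one point, then $a = \pm 1$, and if $a = \pm 1$, then $\nabla u = \pm e$ everywhere. By compactness, $|\tau(\nabla u)|$ is bounded away from one when $|a|$ is, and $\nabla u \to \pm e$ uniformly as $a \to \pm 1$. Since $z$ permutes the axes of $R$, Theorem \ref{axes} shows that $b_R \in \eik_{a_R}$ for some $a_R$.

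\section{The action of a geodesic}\label{action}

The first two lemmas allow properties of axes to be transferred to arbitrary geodesics.

\begin{lemma}\label{connect}
Suppose $|R| \geq 1$ and $|a_R| \leq 1 - \delta$. Let $W = \{d_R \leq |R| + \eps\}$, where $0 < \eps \leq \eps_0(\delta)$. Each level set of $f = b_R - a_R t$ meets $W$ in a path connected, $z$-invariant set of horizontal diameter at most $C(\delta)$. Points of $W$ at horizontal distance at most $r$ are joined in $W$ by a path of horizontal diameter at most $C(\delta,r)$.
\end{lemma}

\begin{proof}
For $x \in W$, the broken geodesic through the points $R^m x$ lies in $W$ by the triangle inequality. Its segments have excess at most $\eps$ with respect to $b_R$, so for small $\eps_0$ the function $f$ increases along it at rate at least $\delta/2$. Being $z$-invariant, $f$ is coarsely Lipschitz in the horizontal distance. These broken geodesics therefore project to uniform quasi-geodesics, which stay near the axis of $R$ in $\hyp$. Sliding along them retracts $W$ onto its intersection with a given level set. The claims now follow from Theorem \ref{axes}.
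\end{proof}

\begin{lemma}\label{closing}
Let $\gamma$ be a ray along which $\sup |\tau| < 1$, with Busemann function $b$. Suppose that $T_j = s_{j+1} - s_j \to \infty$ and that, for some $\alpha_j \in \Gamma$, $\alpha_j^{-1} \gamma'(s_j) \to v \in S_o$ and $u_j = b \circ \alpha_j - s_j$ converges. Then, for $R_j = \alpha_j^{-1}\alpha_{j+1}$,
\[
d_{R_j}(o) = T_j + o(1) = |R_j| + o(1), \quad \limsup |a_{R_j}| < 1, \quad \nabla b_{R_j}(o) \to v.
\]
The axes of $R_j$ in $\hyp$ pass at bounded distance from the projection of $o$.
\end{lemma}

\begin{proof}
The first equality is immediate. The projections of $R_j o$ and $R_j^{-1} o$ tend to the two distinct endpoints of $\gamma_v$. So $R_j$ acts on $\hyp$ with axis at bounded distance and translation length at least $cT_j$. Since $|R_j| \leq T_j + o(1)$, its axes in $\hat N$ cannot become vertical, and $\limsup |a_{R_j}| < 1$. Hence some axis of $R_j$ meets a fixed compact set. On compact sets,
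\begin{equation}\label{shift}
d_{R_j}(x) \geq u_j(R_j x) - u_j(x) = T_j + u_{j+1}(x) - u_j(x) = T_j + o(1),
\end{equation}
which gives the second equality. Finally, $[o,R_j o]$ has excess $o(1)$ with respect to both $b_{R_j}$ and $u_j$, and $\nabla u_j(o) \to v$.
\end{proof}

\begin{proposition}\label{periodic}
For each $v \in S\hat N$, there is $I(v) \in [-1,1]$ such that $b_v \in \eik_{I(v)}$.
\end{proposition}

\begin{proof}
Write $\gamma = \gamma_v$. It suffices to find $a$ and $s_j \to \infty$ such that
\begin{equation}\label{goal}
b_v(z^{\pm 1}\gamma(s_j)) - s_j \to \pm a.
\end{equation}
For then $b_v(z^{\pm 1}x) \geq b_v(z^{\pm 1}\gamma(s_j)) - d(x,\gamma(s_j)) \to b_v(x) \pm a$ for all $x$, and the two inequalities force equality. If $\tau(\gamma'(s_j))$ tends to $1$ or $-1$ along some sequence, then any limit in $\eik$ of translates of $b_v$ based at $\gamma(s_j)$ has a vertical gradient line through the base point, and \eqref{goal} holds.

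Otherwise, choose $s_j$ and $\alpha_j$ as in Lemma \ref{closing}, with $u_j \to u$ and, modulo constants, $b_{R_j} \to u' \in \eik_a$, where $|a| < 1$. Let $W_j$ be the intersection of $\{d_{R_j} \leq d_{R_j}(o) + 1/j\}$ with the level set of $b_{R_j} - a_{R_j}t$ through $o$. By \eqref{shift}, $\nabla u_j - \nabla b_{R_j} \to 0$ on the part of $W_j$ in any compact set. Given $L$, Lemma \ref{connect} provides paths in $W_j$ that start at $o$ and stop when $|t - t(o)|$ first equals $L$. A Hausdorff limit of these is a continuum $K_L \ni o$ in a level set $\Pi$ of $u' - at$. The sets $K_L$ and $z^{\pm 1}K_L$ consist of critical points of $w = u - u'$, so $w$ is constant on each of them by Lemma \ref{sard}.

The surface $\Pi$ is a global cross-section for the gradient flow of $u'$. It is therefore a plane, on which $z$ acts freely, properly, and preserving orientation. Identify it with $\real^2$ so that $z$ is translation by $(0,1)$. The sets $K_L$ lie in a fixed strip $[-C,C] \times \real$, so for each $m \geq 1$ and large $L$ two points of $K_L$ differ by some $(c,m)$ with $|c| \leq 2C$. By H.~Hopf's theorem \cite{HHopf}, a planar continuum with a given chord has a parallel chord $1/m$ times as long. So two points of $K_L$ differ by $(c/m,1)$, and the distance between $K_L$ and $zK_L$ tends to zero as $L \to \infty$. As $w$ is Lipschitz, $w(z^{\pm 1}o) = w(o)$. This is \eqref{goal}.
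\end{proof}

\noindent Write $I(x,y)$ for the value of $I$ at the initial velocity of $[x,y]$.

\begin{corollary}\label{properties}
The following hold:\\
(a) $I$ is continuous, and $d(\gamma_v(0),z^{\pm 1}\gamma_v(T)) - T \to \pm I(v)$ uniformly as $T \to \infty$;\\
(b) $I(\nabla u) = a$ for $u \in \eik_a$, so $I$ is odd, is invariant under $\Gamma$ and the geodesic flow, and equals $\pm 1$ exactly at $\pm e$;\\
(c) $I(x,zy) \geq I(x,y)$, and $I(x,z^m y) \to \pm 1$ as $m \to \pm \infty$;\\
(d) $I(x,y) - I(x',y') \to 0$ uniformly as $[d(x,x') + d(y,y')]/d(x,y) \to 0$.
\end{corollary}

\begin{proof}
The functions in (a) are continuous on $SN$ and decrease to $\pm I$, so $I$ is continuous and Dini's theorem applies. If $v = \nabla u(x)$ with $u \in \eik_a$, they are at least $\pm a$, which proves (b). Comparison with the Busemann function of $[x,y]$ gives $d(x,z^m y) \geq d(x,y) + mI(x,y)$ for all $y$ and $m$, from which (c) follows. With respect to the same function, $[x',y']$ has excess at most $2d(x,x') + 2d(y,y')$. Its velocity is therefore somewhere close to the gradient, which proves (d).
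\end{proof}

For $v \neq \pm e$, the projection of $\gamma_v$ has an endpoint $\xi(v) \in \partial \hyp$, which depends continuously on $v$.

\begin{proposition}\label{coordinates}
For each $x$, the map $(\xi,I) : S_x \setminus \{\pm e\} \to \partial \hyp \times (-1,1)$ is a homeomorphism.
\end{proposition}

\begin{proof}
The map is continuous and proper, so by invariance of domain it suffices to prove injectivity. Assume that distinct rays $\gamma_1,\gamma_2$ from $x$, with Busemann functions $b_1,b_2$, have the same image $(\xi,a)$. The $z$-invariant Lipschitz function $b_1 - b_2$ is nondecreasing along $\gamma_1$ and nonincreasing along $\gamma_2$, strictly so at $x$. Modulo $z$, the rays are at finite Hausdorff distance. So $b_1 - b_2$ has finite limits $w_1 > w_2$ along them.

Choose sparse sequences $s_j,s_j' \to \infty$, elements $\alpha_j \in \Gamma$, and integers $k_j$ such that $\alpha_j^{-1}\gamma_1'(s_j)$ and $z^{-k_j}\alpha_j^{-1}\gamma_2'(s_j')$ converge to vectors at points $o_1$ and $o_2$, and $b_i \circ \alpha_j - s_j \to u_i$. Then $(u_1 - u_2)(o_i) = w_i$ and $s_j' = s_j + ak_j + u_2(o_2) + o(1)$. With $R_j$ and $T_j$ as before, let $m_j = k_{j+1} - k_j$ and
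\[
E_m(y) = d(y,z^m R_j y) - T_j - am.
\]
As in \eqref{shift}, the excess of $[y,z^m R_j y]$ with respect to either $b_i \circ \alpha_j$ is $E_m(y) + o(1)$, uniformly in $m$ and on horizontally bounded sets. Lemma \ref{closing}, applied to both rays, shows that $E_0(o_1)$ and $E_{m_j}(o_2)$ tend to zero and, since $I$ is continuous, that $a_{z^m R_j} \to a$ for $m = 0$ and $m = m_j$.

For any $R$, comparison with $b_R$ gives $|z^l R| \geq |R| + l a_R$. So $|z^m R_j|$ is convex in $m$, and $a_{z^m R_j}$ is monotone. It follows that, uniformly for $m$ between $0$ and $m_j$, one has $a_{z^m R_j} \to a$, an axis of $z^m R_j$ contains a point $x_m$ of a fixed horizontally bounded set, and $E_m(x_m) = \min E_m \to 0$. By Corollary \ref{properties}(a), $E_{m \pm 1}(x_m) \to 0$ as well.

Lemma \ref{connect} now joins $o_1,x_0,\ldots,x_{m_j},o_2$ in succession by a path in a fixed horizontally bounded set, at each point of which some $E_m$ is $o(1)$. Along this path, $\nabla u_1 - \nabla u_2 = o(1)$. By compactness modulo $z$, every number in $[w_2,w_1]$ is a critical value of $u_1 - u_2$. This contradicts Lemma \ref{sard}.
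\end{proof}

Denote the inverse map by $P_x$; it is jointly continuous. Orient $\partial \hyp$ so that $P_x$ preserves orientation, where $S_x$ is oriented as the boundary of the unit ball. The gradient lines of $b_v$ are limits of segments ending on $\gamma_v$, so they all have endpoint $\xi(v)$. Hence
\[
P_x(\xi,a) = \nabla u_{\xi,a}(x)
\]
for a Busemann function $u_{\xi,a} \in \eik_a$, normalized to vanish at a base point. This family is continuous and, modulo constants, equivariant. The next lemma rests on the positivity of a cross-ratio, as in Otal's work on surfaces \cite{Otal}.

\begin{lemma}\label{variation}
Let $K \subset \hat N$ be compact. Near each point of $\partial \hyp \times (-1,1)$, there is a continuous function $\lambda(\xi,a)$, strictly monotone in $\xi$, such that, on $K$,
\[
|u_{\xi,a} - u_{\xi',a}| + |\nabla u_{\xi,a} - \nabla u_{\xi',a}|^2 \leq |\lambda(\xi,a) - \lambda(\xi',a)|.
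\]
\end{lemma}

\begin{proof}
In this proof, a line is a geodesic with $I = a$. Let $\eta_\xi(x) \in \partial \hyp \setminus \{\xi\}$ be the backward endpoint of the line through $x$ to $\xi$. It is continuous and tends to $\eta \neq \xi$ when the projection of $x$ does. By the intermediate value theorem, there is a line from any $\eta \neq \xi$ to $\xi$. Likewise, if $\xi_1,\xi_2,\eta_1,\eta_2$ are in cyclic order, then each line from $\eta_2$ to $\xi_2$ meets a line from $\eta_1$ to $\xi_1$.

The function $u_{\xi,a} + u_{\eta,-a}$ attains its maximum $[\eta,\xi]$ along every line from $\eta$ to $\xi$, so $[\eta,\xi]$ is continuous in $(\eta,\xi,a)$. Set $w = u_{\xi_2,a} - u_{\xi_1,a}$ and $D(\eta) = [\eta,\xi_2] - [\eta,\xi_1]$. Then
\[
D(\eta_{\xi_2}(x)) \leq w(x) \leq D(\eta_{\xi_1}(x)).
\]
At an intersection point as above, this gives $D(\eta_2) \leq D(\eta_1)$, so $D$ is monotone. Let $K'$ be a compact neighborhood of $K$ containing the base point. For $(\xi,a)$ near the given point, $\eta_\xi(K')$ lies in a fixed arc $[\eta',\eta'']$ away from $\xi$. Thus
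\[
\sup_{K'} |w| \leq D(\eta') - D(\eta'') = \lambda_0(\xi_2,a) - \lambda_0(\xi_1,a),
\]
where $\lambda_0 = [\eta',\xi] - [\eta'',\xi]$. The $C^{1,1}$ bound gives $\sup_K |\nabla w|^2 \leq C \sup_{K'} |w|$. Take $\lambda$ to be a multiple of $\lambda_0$ plus an angular coordinate.
\end{proof}

\section{An integral formula for $I$}\label{formula}

Let $\mu$ be the Liouville measure $d\vol \, dv$ on $SN$, and let $F(a) = \int_{\{I > a\}} \tau \, d\mu$.

\begin{theorem}\label{identity}
The level sets of $I$ are null, and for $-1 < a < a' < 1$,
\[
\int_{\{a < I < a'\}} (1 - I\tau) \, d\mu = 2 \int_a^{a'} F(s) \, ds.
\]
\end{theorem}

\noindent The proof applies Stokes' theorem to coordinate rectangles in $S_x$. Their sides are \textbf{parallels}, along which $I$ is constant, and \textbf{meridians}, along which $\xi$ is constant. Neither is known to be rectifiable.

Identify vectors with covectors, and write $*v = \iota_v \, d\vol$. For a piecewise smooth path $c$ in $S_x$, let $A(c) = \frac{1}{2}\int c \wedge dc \in \Lambda^2 T_x^* \hat N$. If $c$ is closed, with winding number $n_c$, then
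\begin{equation}\label{stokes}
A(c) = \int_{S_x} n_c(v) \, {*v} \, dv.
\end{equation}
The additive constant in $n_c$ is immaterial. Call a continuous path \textbf{tame} if its image is null and closing it by a piecewise smooth path produces an integrable winding number. Equation \eqref{stokes} extends $A$ additively to tame paths. Write $V(c) = \sup \sum |c(s_{i+1}) - c(s_i)|^2$, the supremum being over all partitions.

\begin{lemma}\label{winding}
Let $c$ be a simple arc in $\mathbb{C}$ and $n$ the winding number of $c$ closed by its chord. Then $|n| \leq M$ for a function $M$, upper semicontinuous off the endpoints of $c$, with $\int M \leq C V(c)$.
\end{lemma}

\begin{proof}
Let $c$ run from $p$ to $q$, and set $\delta(y) = \min(|y-p|,|y-q|)$. In the coordinate $\zeta = \log \frac{q-y}{p-y}$, the interior of $c$ lifts to disjoint curves $\tilde c + 2\pi i j$. These cut the plane into strips $D_j = D_0 + 2\pi i j$, labeled so that $0 \in D_0$ and $\tilde c$ separates $D_0$ from $D_1$. The principal value of $\zeta(y)$ lies in $D_{-n(y)}$. Let $r_j$ be the supremum of $\delta$ over the part of $\tilde c$ where $|\mathrm{Im}\,\zeta - 2\pi j| \leq \pi$, or zero if that part is empty.

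Move from $y$ to infinity, perpendicularly away from the line $pq$. Along the way, $\delta$ increases, and the principal value of $\zeta$ passes from $D_{-n(y)}$ to $D_0$ with $|\mathrm{Im}\,\zeta| < \pi$. It crosses $|n(y)|$ translates of $\tilde c$. So $|n(y)|$ is at most the number $M(y)$ of $j$ with $r_j \geq \delta(y)$, and $\int M \leq 2\pi \sum r_j^2$.

For each $j$ with $r_j > 0$, start at a point of the $j$-th part where $\delta \geq r_j/2$, and follow $c$ until it has moved a distance $r_j/20$. On this subarc, $\mathrm{Im}\,\zeta$ changes by less than one. The subarcs for even $j$ are therefore disjoint, as are those for odd $j$, and $\sum r_j^2 \leq 800 V(c)$.
\end{proof}

\noindent The lemma applies to short arcs in $S_x$ by central projection, with great circles as chords.

\begin{lemma}\label{parallels}
Fix $a$ and an arc $B \subseteq \partial \hyp$. For almost every $x$, the parallel $P_x(B \times \{a\})$ is tame. The $2$-form $\Lambda_a(B)$ obtained by applying $A$ to it is the limit in $L^1_{\mathrm{loc}}$ of $\frac{1}{2}\sum du_{\xi_i,a} \wedge du_{\xi_{i+1},a}$ as the mesh of the partition $(\xi_i)$ of $B$ tends to zero.
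\end{lemma}

\begin{proof}
Work locally, and use $s = \lambda$ from Lemma \ref{variation} as the parameter on $B$. Then $\partial_s u_s(x)$ is bounded. Almost every $(x,s)$ is a Lebesgue point of it with respect to the boxes $B(x,r) \times (s - r^2,s + r^2)$. At such a point, for fixed $\eps > 0$ and $r = \eps|s' - s|^{1/2}$, the mean oscillation of $u_{s'} - u_s$ over $B(x,r)$ is $o(|s' - s|)$. The $C^{1,1}$ bound gives
\[
|\nabla u_{s'}(x) - \nabla u_s(x)| \leq Cr + r^{-1} o(|s' - s|).
\]
So, for almost every $x$, the path $c(s) = \nabla u_s(x)$ satisfies $|c(s') - c(s)|^2 = o(|s' - s|)$ at almost every $s$. By Egorov's theorem, this is uniform for $s$ in a set of nearly full measure. On intervals that miss that set, one still has $|c(s') - c(s)|^2 \leq |s' - s|$. Hence the subarcs $c_i$ of a partition satisfy $\sum V(c_i) \to 0$ with the mesh, boundedly in $x$. In particular, $c$ has null image. By Lemma \ref{winding}, each $c_i$ is tame and $A(c_i) = \frac{1}{2} c(s_i) \wedge c(s_{i+1}) + O(V(c_i))$. Dominated convergence completes the proof.
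\end{proof}

\noindent It follows that the level sets of $I$ are null and that $F$ is continuous.

Write $\rho(x,y) = d(x,y)$ when it is to be differentiated. The directions from $x$ to the points of a vertical segment $\sigma$, whose line misses $x$, form a smooth simple arc $c$. Let
\[
\beta_\sigma(x) = A(c) = \frac{1}{2} \int_\sigma d_x\rho \wedge d_x (\partial_t \rho) \, dt,
\]
where $\partial_t$ acts on $y \in \sigma$. This is a closed $2$-form in $x$.

\begin{lemma}\label{meridians}
For $a < a'$, each meridian $P_x(\{\xi\} \times [a,a'])$ is tame. The $2$-form $\beta_\xi^{a,a'}(x)$ obtained by applying $A$ to it is continuous in all its variables and closed in $x$. If $x_j \to x$, and $\sigma_j = [y_j,y_j']$ are vertical segments whose projections tend to $\xi$, with $I(x_j,y_j) \to a$ and $I(x_j,y_j') \to a'$, then $\beta_{\sigma_j}(x_j) \to \beta_\xi^{a,a'}(x)$.
\end{lemma}

\begin{proof}
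The rays with directions in the meridian $E$ stay at bounded horizontal distance from one hyperbolic ray. Up to time $2T$, they fill a volume at most $CT^2$. By the Cauchy--Schwarz inequality and \eqref{jacobi},
\[
(|E|T)^2 \leq CT^2 \int_E \int_T^{2T} (\det J)^{-1} \, ds \, dv = o(T^2).
\]
So $E$ is null.

Say that a vertical segment $[y,y']$ \textbf{crosses} $[a,a']$ from $x$ if $I(x,y) = a$, $I(x,y') = a'$, and $a \leq I(x,\cdot) \leq a'$ along it. By Corollary \ref{properties}(c), every vertical line missing $x$ contains such a segment. Let $(x_j,\xi_j,a_j,a_j') \to (x,\xi,a,a')$, and let $\sigma_j$ cross $[a_j,a_j']$ from $x_j$, with projections tending to $\xi$. Its arc of directions $c_j$ joins the bottom of a rectangle $P_{x_j}(B_j \times [a_j,a_j'])$ to the top within that rectangle, where the arcs $B_j \ni \xi_j$ shrink to $\xi$. Since $E$ is compact and null, the areas of these rectangles tend to zero.

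Form a loop from $c_j$, the meridian at $\xi_j$, and two parallels in the boundary of the rectangle. As $c_j$ and the meridian are simple, its winding number is zero outside the rectangle and $0$ or $\pm 1$ inside. The two parallels have $V \to 0$ by Lemma \ref{variation}. Replace them by chords. By Lemma \ref{winding}, the winding number of the new loop tends to zero in $L^1$; semicontinuity extends the bound to points of the discarded parallels, which are nowhere dense. Taking constant data shows that every meridian is tame, and in general
\begin{equation}\label{crossing}
\beta_{\sigma_j}(x_j) - \beta_{\xi_j}^{a_j,a_j'}(x_j) \to 0.
\end{equation}
Thus, given $\eps$, there is one vertical line whose crossing segments approximate $\beta$ within $\eps$ for all data near $(x,\xi,a,a')$. On that line, limits of crossing segments are crossing segments. This proves continuity.

Now let $\sigma_j$ be as in the statement. By Corollary \ref{properties}(c) and (d), $y_j'$ lies far above $y_j$. Move $y_j$ to a minimum of $I(x_j,\cdot)$ on the first unit interval of $\sigma_j$, and $y_j'$ to a maximum on the last. By (c) the result is a crossing segment, and by (d) its data still tend to $a$ and $a'$. The discarded arcs of directions have bounded length by \eqref{jacobi}, and their diameters tend to zero, so their contributions to $A$ tend to zero. Convergence follows from \eqref{crossing}. In particular, by (d), $\beta_\xi^{a,a'}$ is a locally uniform limit of closed forms.
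\end{proof}

Decompose
\[
u_{\xi,a}(p,t) = at + \bar u_{\xi,a}(p) + \tilde u_{\xi,a}(p,t),
\]
where $\tilde u$ is periodic in $t$ with mean zero. The family $\tilde u$ is equivariant, with no ambiguity of constants. For a $z$-invariant $2$-form $\beta$, let $\langle \beta \rangle = \int_0^1 \iota_e \beta \, dt$, a $1$-form on $\hyp$.

A \textbf{cocycle} is a $G$-equivariant family $\theta_\xi$ of closed $1$-forms on $\hyp$, continuous on $\hyp \times \partial\hyp$. Its \textbf{period} at $g \neq 1$ is $\int_p^{gp} \theta_\xi$, where $\xi$ is the attracting point of $g$. Examples are $d\bar u_a = (d\bar u_{\xi,a})_\xi$ and
\[
\theta_\xi^{a,a'} = \tfrac{1}{2}(a' \, d\bar u_{\xi,a'} - a \, d\bar u_{\xi,a}) - \langle \beta_\xi^{a,a'} \rangle.
\]
The next computation is an asymptotic version of Pohl's formula for lines linking space curves \cite{Pohl}.

\begin{lemma}\label{periods}
The cocycles $\theta^{a,a'}$ and $\int_a^{a'} d\bar u_s \, ds$ have the same periods.
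\end{lemma}

\begin{proof}
Let $g$ have axis from $\eta$ to $\xi$, let $R \in \Gamma$ be a lift, and let $\ell(s)$ be the period of $d\bar u_s$. Identify the vertical plane over the axis with $\real^2$, so that $e$ is the first coordinate field and $z$ and $R$ act by $(1,0)$ and $(0,1)$. Restrict all forms to this plane. Then $du_{\xi,s}$ is periodic, with mean $c(s) = (s,\ell(s) + s\vartheta(R))$. The period of $\langle \beta^{a,a'} \rangle$ is the integral $\Phi(a,a')$ of $\beta_\xi^{a,a'}$ over the unit square. It suffices to show that
\begin{equation}\label{sector}
\Phi(a,a') = \frac{1}{2}\int_a^{a'} c \wedge dc = \frac{1}{2}[a'\ell(a') - a\ell(a)] - \int_a^{a'} \ell(s) \, ds.
\end{equation}

Put $x = TX$ and $y = TY$, where $X$ and $Y$ are bounded and $Y - X$ stays in a compact subset of the open upper half-plane. As $T \to \infty$, $\rho/T$ tends to $\rho_\infty = \|Y - X\|_\infty$, where $\|\cdot\|_\infty$ is the asymptotic norm of $\langle z,R \rangle$. The horizontal distance from $x$ to $y$ is comparable to $\rho$, so $I(x,y)$ stays away from $\pm 1$. By Corollary \ref{properties}(d), along a subsequence it converges locally uniformly to a continuous function $s = s(X,Y)$. Proposition \ref{coordinates} and equivariance give, uniformly,
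\begin{equation}\label{decouple}
d_x\rho = -du_{\xi,s}(x) + o(1) \quad \textrm{and} \quad d_y\rho = -du_{\eta,-s}(y) + o(1).
\end{equation}
Averaging shows that $\rho_\infty$ is $C^1$, with $d_Y \rho_\infty = -d_X \rho_\infty = c(s)$. In particular, $s$ is the first partial derivative of the norm. So there are $Y_i = (r_i,1)$, $r_0 < r_1$, such that $a_i(X) = s(X,Y_i)$ satisfy $a_0(0) = a$ and $a_1(0) = a'$.

Let $\sigma_T = [TY_0,TY_1]$, let $\varphi$ be a smooth function supported near $X = 0$, and write $\varphi_T(x) = \varphi(x/T)$. By Lemma \ref{meridians} and equivariance,
\[
T^{-2}\int \varphi_T \, \beta_{\sigma_T} \to \int \varphi(X) \, \Phi(a_0(X),a_1(X)) \, dX.
\]
On the other hand, integration by parts gives, with $Y = (r,1)$,
\[
T^{-2}\int \varphi_T \, \beta_{\sigma_T} = \frac{1}{2T^2}\int_{\sigma_T} \int \partial_t\rho \; d\varphi_T \wedge d_x\rho \; dt \to \frac{1}{2}\int_{r_0}^{r_1} \int \partial_r \rho_\infty \; d\varphi \wedge d_X\rho_\infty \; dr.
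\]
The limit of the product is the product of the means because, by \eqref{decouple}, one factor oscillates only in $y$ and the other only in $x$. For a smooth norm, integrating by parts again turns the last expression into
\[
\int \varphi(X) \Big[\frac{1}{2}\int_{a_0(X)}^{a_1(X)} c \wedge dc\Big] dX.
\]
The bracket is the signed area of a sector of the dual unit ball, so the equality passes to $C^1$ limits of smooth norms. Letting $\varphi$ concentrate at the origin proves \eqref{sector}.
\end{proof}

It remains to pair cocycles. The pairing below is a relative of the intersection number of geodesic currents \cite{Bon, Otal}.

\begin{proof}[Proof of Theorem \ref{identity}]
Choose $\chi \in C_c^\infty(\hyp)$ with $\sum_{g \in G} \chi \circ g = 1$. Then $\int d\chi \wedge \psi = 0$ for every bounded $G$-invariant $1$-form $\psi$, and $\int \chi \, \psi \wedge df = \int f \, d\chi \wedge \psi$ for closed $\psi$. Fix $s \in (-1,1)$. For a partition $(\xi_i)$ of $\partial\hyp$, abbreviate $u_i = u_{\xi_i,s}$; limits of sums are taken as the mesh tends to zero. For a cocycle $\theta$, let
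\[
L_s(\theta) = \lim \sum \int \chi \, \theta_{\xi_i} \wedge d(\bar u_{i+1} - \bar u_i) = \int d\chi \wedge \oint \theta_\xi \, d_\xi \bar u_{\xi,s}.
\]
By Lemma \ref{variation}, the Stieltjes integral exists and $|L_s(\theta)| \leq C \sup|\theta|$, locally uniformly in $s$.

\emph{Step 1: $L_s(\theta)$ depends only on the periods of $\theta$.} Suppose they vanish. Let $\phi_r$ be the unit-speed flow on $\hyp$ toward $\xi$, and set
\[
f_T(p,\xi) = -\frac{1}{T}\int_0^T \Big[\int_p^{\phi_r(p)} \theta_\xi\Big] dr, \quad \textrm{so that} \quad d_p f_T = \theta_\xi - \frac{1}{T}\int_0^T \phi_r^*\theta_\xi \, dr.
\]
The last average tends to zero uniformly. Along horocycles, this is because $\phi_r$ contracts them. Along the flow, it is because measures on closed orbits are dense among the invariant measures of the hyperbolic geodesic flow \cite{Sig}. It therefore suffices to treat $\theta = d_p f$ with $f$ invariant. In that case, $L_s(\theta)$ equals
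\[
\mathscr{B}(\chi,f) = \lim \sum \int (\bar u_{i+1} - \bar u_i) \, d\chi \wedge d_p f(\cdot,\xi_i).
\]
This bilinear expression is unchanged when constants are added to the $\bar u_i$, so it is $G$-invariant. Hence
\[
\mathscr{B}(\chi,f) = \sum_g \mathscr{B}(\chi,(\chi \circ g) f) = \sum_g \mathscr{B}(\chi \circ g^{-1},\chi f) = \mathscr{B}(1,\chi f) = 0.
\]

\emph{Step 2: $2F(s) = L_s(d\bar u_s)$.} The full parallel at height $s$ bounds $\{I > s\} \cap S_x$. By \eqref{stokes} and Lemma \ref{parallels},
\[
2F(s) = \lim \sum \int_{\hyp \times [0,1]} \chi \, dt \wedge du_i \wedge d(u_{i+1} - u_i).
\]
The terms mixing $\bar u$ and $\tilde u$ vanish on integration in $t$, and those in $\bar u$ alone give $L_s(d\bar u_s)$. Those in $\tilde u$ alone give $\int d\chi \wedge \psi$, where $\psi = \int_0^1 \oint d_p\tilde u \; d_\xi \tilde u \, dt$ is invariant, so they contribute zero.

\emph{Step 3: Stokes' theorem on rectangles.} Fix $a < a'$, write $\theta = \theta^{a,a'}$ and $B_i = [\xi_i,\xi_{i+1}]$, and let $\Omega_i(x)$ be the integral of $*v$ over $P_x(B_i \times [a,a'])$. By \eqref{stokes}, almost everywhere,
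\[
\Omega_i = \Lambda_a(B_i) - \Lambda_{a'}(B_i) + \beta_{\xi_{i+1}}^{a,a'} - \beta_{\xi_i}^{a,a'}.
\]
For $u,u' \in \eik_a$, integration by parts in $t$ gives
\[
\langle du \wedge du' \rangle = a \, d(\bar u' - \bar u) + d\int_0^1 \partial_t \tilde u \, (\tilde u' - \tilde u) \, dt.
\]
Lemma \ref{parallels} therefore implies, in the sense of distributions, that
\[
\langle \Omega_i \rangle = -(\theta_{\xi_{i+1}} - \theta_{\xi_i}) + d_p[\nu_p(B_i)],
\]
where $\nu_p$ is the difference between the values of $\frac{1}{2}\int_0^1 \partial_t \tilde u \; d_\xi \tilde u \, dt$ at the heights $a$ and $a'$. This is an equivariant family of signed measures on $\partial\hyp$ with bounded total variation. Now
\[
\int_{\{a < I < a'\}} d\bar u_{\xi(v),s}(v) \, d\mu = \lim \sum \int_{\hyp \times [0,1]} \chi \, d\bar u_i \wedge \Omega_i = -\lim \sum \int \chi \, d\bar u_i \wedge \langle \Omega_i \rangle.
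\]
The terms in $\nu$ give $-\int d\chi \wedge \oint d\bar u_{\xi,s} \, \nu_p(d\xi)$, which vanishes by invariance. Summation by parts turns the others into $L_s(\theta)$. By Step 1 and Lemma \ref{periods},
\begin{equation}\label{reciprocity}
\int_{\{a < I < a'\}} d\bar u_{\xi(v),s}(v) \, d\mu = \int_a^{a'} L_s(d\bar u_r) \, dr.
\end{equation}

\emph{Step 4: Conclusion.} The function $d\tilde u_{\xi(v),s}(v)$ is the derivative of a bounded function along the geodesic flow, so it integrates to zero over $\{a < I < a'\}$. The integrand on the left of \eqref{reciprocity} may thus be replaced by $du_{\xi(v),s}(v) - s\tau(v)$. Take $s = a$. As $a' \to a$, continuity and Step 2 give
\[
(1 + o(1)) \int_{\{a < I < a'\}} (1 - I\tau) \, d\mu = (2F(a) + o(1))(a' - a),
\]
locally uniformly in $a$. Summing over fine partitions proves the theorem.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof main}

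The last step is valid in every dimension.

\begin{proposition}\label{rigidity}
Let $N$ be a compact Riemannian manifold of dimension $n \geq 2$, $e$ a unit vector field, and $\tau = h(e,\cdot)$. Let $I : SN \to [-1,1]$ be continuous and onto, with null level sets, and define $F$ as above. If
\begin{equation}\label{general identity}
\int_{\{a < I < a'\}} (1 - I\tau) \, d\mu = (n-1)\int_a^{a'} F(s) \, ds
\end{equation}
whenever $-1 < a < a' < 1$, then $I = \tau$.
\end{proposition}

\begin{proof}
Normalize $\mu$ to have mass one. Then $\tau$ has density $\varphi(x) = c_n(1 - x^2)^{(n-3)/2}$, and
\[
F_0(r) = \int_{\{\tau > r\}} \tau \, d\mu = \frac{(1 - r^2)\varphi(r)}{n-1}.
\]
Let $Q(a) = \int_{\{I > a\}} (1 - a\tau) \, d\mu$. Writing $1 - a\tau = (1 - I\tau) + (I - a)\tau$ and applying \eqref{general identity} and Fubini's theorem, one finds that $Q(a) = n\int_a^1 F$. So $Q$ is $C^1$, with $Q' = -nF$. Since $0 < Q(a) < 1$, there is a unique $C^1$ function $r(a) \in (-1,1)$ such that
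\[
Q(a) = \int_{r(a)}^1 (1 - ax)\varphi(x) \, dx.
\]
As $a \to \pm 1$, $Q(a)$ tends to $0$ or, respectively, $1$, so $r(a) \to \pm 1$.

The sets $\{I > a\}$ and $\{\tau > r\}$ have the same mass for the positive measure $(1 - a\tau)\mu$, and $\tau/(1 - a\tau)$ is strictly increasing in $\tau$. Hence $F(a) \leq F_0(r)$, with equality only if the two sets agree almost everywhere. Differentiating the definition of $r$ gives
\[
(1 - ar)\varphi(r) r' = nF(a) - F_0(r) \leq (1 - r^2)\varphi(r).
\]
Consequently,
\[
\frac{d}{da}\Big[\frac{a - r}{\sqrt{1 - r^2}}\Big] = \frac{(1 - r^2) - (1 - ar)r'}{(1 - r^2)^{3/2}} \geq 0.
\]
At the same time,
\[
-\sqrt{\frac{1+r}{1-r}} \leq \frac{a - r}{\sqrt{1 - r^2}} \leq \sqrt{\frac{1-r}{1+r}}.
\]
The left side tends to zero as $a \to -1$, and the right side as $a \to 1$. The nondecreasing function in the middle therefore vanishes. So $r = a$ and $F = F_0$, and $\{I > a\} = \{\tau > a\}$ almost everywhere for each $a$. By continuity, $I = \tau$.
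\end{proof}

\noindent By Theorem \ref{identity} and Proposition \ref{rigidity}, $dt(\gamma') = I(\gamma')$ is constant along every geodesic $\gamma$. Thus $\mathrm{Hess}\,t = 0$ and $\omega_z$ is parallel. This proves Theorem \ref{main}.

\section{Proof of Theorem \ref{open closed}}\label{proof open}

In this section, $N$ has any dimension $n \geq 2$ and $z$ is nontrivial; the other cases are immediate. By the inverse function theorem, $\exp_x^{-1}(zx)$ depends continuously in $C^1$ on the metric in $\mathscr{N}$, which proves closedness. The following reduces openness to finding a Killing field.

\begin{lemma}\label{killing}
If a Killing field $W$ of a metric with no conjugate points generates a circle action whose orbits represent $z$, then $\omega_z$ is parallel.
\end{lemma}

\begin{proof}
Since $\nabla_W W = -\frac{1}{2}\nabla|W|^2$, the orbits on which $|W|$ is largest and smallest are closed geodesics. Both have length $|z|$, so $|W|$ is constant and all orbits are geodesics. Thus $W$ is a constant multiple of $\omega_z$, and $\nabla W$ is both symmetric and skew.
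\end{proof}

Suppose $\omega_z$ is parallel for $h_0$. Let $W$ be its unit multiple, and let $h_j \to h_0$ in $\mathscr{N}$. After pulling back by diffeomorphisms close to the identity, one may assume that $\dv_{h_0} h_j = 0$ and $h_j \to h_0$ in $C^4$. This is Ebin's gauge \cite{Ebin}. It follows from the implicit function theorem in H\"older spaces, since $V \mapsto \dv_{h_0} \mathcal{L}_V h_0$ is elliptic and is invertible on the orthogonal complement of the Killing fields, in which all divergences lie.

The tensors $k_j = \mathcal{L}_W h_j$ are divergence free for $h_0$ and have mean zero under the flow of $W$. By Lemma \ref{killing}, it suffices to show that they vanish for large $j$. Assume otherwise, and pass to a subsequence along which $\kappa_j = k_j/\|k_j\|_{L^2}$ converges weakly to some $\kappa$. It will be shown both that $\kappa \neq 0$ and that $\kappa = 0$.

\emph{Step 1: An estimate.} This adapts the argument of E.~Hopf \cite{EHopf} and Green \cite{Green}. Work with $h_j$ and suppress the index. Let $X$ denote covariant differentiation along the geodesic flow, $\mathcal{R}$ the Jacobi operator, and $U$ the stable solution of $XU + U^2 + \mathcal{R} = 0$. It is symmetric, measurable, and bounded independently of $j$ \cite{Eb73}. The field $Y = \nabla_v W - UW$ satisfies $XY + UY = X^2 W + \mathcal{R}W$; that is,
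\begin{equation}\label{transport}
h(XY + UY,y) = (\nabla_v k)(v,y) - \tfrac{1}{2}(\nabla_y k)(v,v)
\end{equation}
for all $y$. It follows that
\begin{equation}\label{energy}
X[h(Y,W)] = |Y|^2 + (\nabla_v k)(v,W) - \tfrac{1}{2}(\nabla_W k)(v,v).
\end{equation}
Integrate over $SN$, with fibers of mass one, and then integrate by parts on $N$. This yields
\[
\|Y\|_{L^2}^2 = \frac{1}{n}\int_N \big[\tfrac{1}{2}|k|^2 - \tfrac{1}{4}(\mathrm{tr}\,k)^2\big] \, d\vol \leq C\|k\|_{L^2}^2.
\]

\emph{Step 2: $\kappa \neq 0$.} This is a velocity averaging argument in the spirit of \cite{GLPS}. Assume $\kappa = 0$. Take a chart in which $h_0$ is within $\eps_0$ of the Euclidean metric, and let $K$ be $\kappa_j$ times a cutoff function in that chart. Extend \eqref{transport} by homogeneity to $\frac{1}{2} < |v| < 2$. By Step 1, it takes the form
\[
\partial_{x_l} K(v,v) = v \cdot \partial_x q_l + \dv_v \, p_l + p_l', \qquad l = 1,\ldots,n,
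\]
with $q$, $p$, and $p'$ bounded in $L^2(dx \, dv)$. Take the Fourier transform in $x$, with dual variable $\zeta$. Test against smooth functions of $v$ of size $1/\eps$ supported where $|v \cdot \zeta| \leq \eps|\zeta|$. This gives, with norms in $L^2(dv)$,
\[
\big|\hat K(\zeta)|_{\zeta^\perp}\big| \leq C\eps|\hat K(\zeta)| + C\sqrt{\eps}\,\|\hat q(\zeta)\| + C_\eps|\zeta|^{-1}\big(\|\hat p(\zeta)\| + \|\hat p'(\zeta)\|\big).
\]
The divergence condition bounds the remaining components $\hat K(\zeta)(\zeta/|\zeta|,\cdot)$ in $L^2(\{|\zeta| > L\})$ by $C(n)\eps_0\|K\| + C/L$. The frequencies $|\zeta| \leq L$ contribute $o(1)$ by weak convergence. Fix $\eps_0$ small, and let $j \to \infty$, $L \to \infty$, and $\eps \to 0$, in that order. One finds that $\|K\| \to 0$. A partition of unity then contradicts $\|\kappa_j\| = 1$.

\emph{Step 3: $\kappa = 0$.} Divide \eqref{energy} by $\|k_j\|$ and pass to the limit. The quadratic term tends to zero in $L^1$. Since $W$ is parallel for $h_0$, one obtains for that metric
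\[
Xq = (\mathcal{L}_W \kappa)(v,v),
\]
where $q$ is homogeneous of degree one and square integrable on $SN$. The flow of $W$ is isometric, so this equation and $\dv\,\kappa = 0$ hold for each Fourier component. The mean of $\kappa$ vanishes, so one may assume that $\mathcal{L}_W$ acts on $\kappa$ and $q$ as multiplication by $i\nu \neq 0$.

Let $E$ be the unit sphere bundle of $W^\perp$. The geodesic flow preserves $E$ and its natural measure, so its generator there is $-i\nu \mathcal{A}$ for a self-adjoint operator $\mathcal{A}$. For $w \in E$, set $q_\lambda(w) = q(w + \lambda W)$, $f_2 = \kappa(w,w)$, $f_1 = \kappa(w,W)$, and $f_0 = \kappa(W,W)$. Then $\|q_\lambda\|^2$ is locally integrable in $\lambda \in \real$, and for almost every $\lambda$,
\[
(\lambda - \mathcal{A})q_\lambda = f_2 + 2\lambda f_1 + \lambda^2 f_0.
\]
Let $f$ be the spectral projection of $f_2 + 2\mathcal{A}f_1 + \mathcal{A}^2 f_0$ to $[-L,L]$, and $m$ its spectral measure. Then $f = (\lambda - \mathcal{A})q_\lambda'$, where $q_\lambda'$ is the projection of $q_\lambda - 2f_1 - (\lambda + \mathcal{A})f_0$. Hence
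\[
\int_{-L}^L \int_{-L}^L \frac{d\lambda}{(\lambda - x)^2} \, dm(x) < \infty.
\]
The inner integral is always infinite, so $m = 0$. Thus $f_2 + 2\mathcal{A}f_1 + \mathcal{A}^2 f_0 = 0$ as a distribution.

Define a distributional vector field $V$ by $2i\nu \, h_0(V,W) = f_0$ and $i\nu \, h_0(V,w) = f_1 + \frac{1}{2}\mathcal{A}f_0$. The components of $\mathcal{L}_V h_0$ on $(W,W)$, $(w,W)$, and $(w,w)$ are $f_0$, $f_1$, and $-2\mathcal{A}f_1 - \mathcal{A}^2 f_0 = f_2$. So $\kappa = \mathcal{L}_V h_0$. Since $\dv\,\kappa = 0$, elliptic regularity shows that $V$ is smooth, and integration by parts shows that $\kappa = 0$. This contradiction proves Theorem \ref{open closed}.

\section{Additional results and questions}

Theorem \ref{main} and de Rham's theorem describe all metrics with no conjugate points on the product of a surface and a circle.

\begin{corollary}
Let $\Sigma$ be a closed orientable surface of genus at least two. A smooth metric on $\Sigma \times S^1$ has no conjugate points if and only if it is isometric to $(\hat\Sigma \times \real/\ell\integer)/\pi_1(\Sigma)$ for some $\ell > 0$, where $\hat\Sigma$ is the universal cover of a metric on $\Sigma$ with no conjugate points and $\pi_1(\Sigma)$ acts on the circle by rotations.
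\end{corollary}

The construction of $I$ and the proof of Theorem \ref{identity} use dimension three in several places, notably Lemmas \ref{sard}, \ref{variation}, and \ref{winding}. By Proposition \ref{rigidity}, an affirmative answer to the following would prove the center theorem in every dimension.

\begin{question}
Let $N$ be a compact Riemannian manifold with no conjugate points, of dimension at least four, and $z$ a central element with $|z| = 1$. Does $b_v(zx) - b_v(x)$ define a continuous first integral, with null level sets, that satisfies \eqref{general identity}?
\end{question}

\end{document}
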